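\documentclass[10pt]{amsart}

\usepackage{amsfonts, amssymb, amsmath, amsthm}
\usepackage{hyperref}
\usepackage[margin=1.4in]{geometry}

\def \C{\mathbb{C}}
\def \A{\mathbb{A}}
\def \G{\mathbb{G}}
\def \PP{\mathbb{P}}
\def \k{{\bf k}}
\def \cE{\mathcal{E}}
\def \cF{\mathcal{F}}
\def \cM{\mathcal{M}}
\def \cO{\mathcal{O}}
\def \cP{\mathcal{P}}
\def \cV{\mathcal{V}}
\def \cW{\mathcal{W}}
\def \cX{\mathcal{X}}
\def \cY{\mathcal{Y}}
\def \Spec{\operatorname{Spec}}
\def \SL{\operatorname{SL}}
\def \GL{\operatorname{GL}}
\def \Sp{\operatorname{Sp}}
\def \Hom{\operatorname{Hom}}
\def \Ext{\operatorname{Ext}}
\def \Aut{\operatorname{Aut}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{THM}{Theorem}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
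\newtheorem{remark}[theorem]{Remark}
\newtheorem*{REM}{Remark}
\newtheorem*{QUESTION}{Question}

\begin{document}
\title[A smooth stack that is not locally a quotient]{A smooth algebraic stack that is not \'etale locally a quotient stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any algebraically closed field, we construct a smooth algebraic stack of finite type, with affine diagonal and trivial generic stabilizer, and a point on it no \'etale neighborhood of which is a quotient stack. Hence the local structure theorem of Alper, Hall and Rydh does not extend to non-reductive stabilizers, even if quotients by $\GL(n)$ are allowed. The same stack answers Rydh's question on stacks of global type in the negative, and shows that Totaro's question on the resolution property of smooth stacks has a negative answer even \'etale locally.
\end{abstract}

\maketitle
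\tableofcontents

\section*{Introduction}
In this paper we show that a smooth algebraic stack with affine diagonal need not be a quotient stack locally in the \'etale topology, even when it contains a variety as a dense open substack. By a \emph{quotient stack} we mean a stack $[V/\GL(n)]$ with $V$ an algebraic space.

The expectation that algebraic stacks are locally quotients was formulated as a conjecture by Alper \cite{Alper}, for points with linearly reductive stabilizer. It was confirmed by Alper, Hall and Rydh \cite[Theorem 1.1]{AHR}: on a stack with affine stabilizers, such a point $x$ has an \'etale neighborhood $[\Spec A/G_x]$, where $G_x$ is the stabilizer. They note that this fails for $G_x=\G_a$, but their example is still a quotient stack, and they leave open whether a point with non-reductive stabilizer always has an \'etale neighborhood $[\Spec A/\GL(n)]$ (see \cite[Sections 1.1 and 1.2]{AHR}). Earlier, Rydh called a stack \emph{of global type} if it has a representable \'etale cover $[V/\GL(n)]$ with $V$ quasi-affine, and asked whether every quasi-compact stack with quasi-affine diagonal is of global type \cite[end of Section 2]{Rydh}. The substance of this question is the case of affine diagonal. Otherwise the inertia may simply fail to be affine, as it does for the non-affine group schemes of \cite[VII.3]{Raynaud}.

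These are local forms of Totaro's question whether every smooth stack with affine diagonal has the \emph{resolution property}, meaning that each coherent sheaf is a quotient of a vector bundle \cite[Question 2]{Totaro}. Smooth Deligne--Mumford stacks with trivial generic stabilizer are quotient stacks \cite[Theorem 2.18]{EHKV}. The standard examples of non-quotient stacks with affine stabilizers include a $\G_m$-gerbe over a singular surface \cite[Example 3.12]{EHKV} and the stack of genus zero prestable curves with at most two nodes, whose diagonal is not quasi-affine \cite{Kresch}. Both are of global type (see \cite[Section 2]{Rydh}). According to \cite{BHM}, no smooth stack with affine diagonal was known to lack the resolution property even globally.

We work over an algebraically closed field $\k$ of arbitrary characteristic. Our main result, proved in Section \ref{sec-proof}, answers all three questions.

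\begin{THM}[Main theorem] \label{th-intro-main}
There is an irreducible smooth algebraic stack $\cX$ of finite type over $\k$, with affine diagonal and with a dense open substack that is a scheme, and there is a closed point $x$ of $\cX$ whose stabilizer is a vector group, with the following property. Let $p:\cW\to\cX$ be a morphism of one of these kinds:
\begin{itemize}
\item[(a)] \'etale (not necessarily representable), with $x$ in its image;
\item[(b)] representable, separated, quasi-finite and flat, with $x$ in its image;
\item[(c)] finite and surjective.
\end{itemize}
Then $\cW$ is not a quotient stack. In particular, $\cX$ is not of global type, and no \'etale neighborhood of $x$ has the resolution property.
\end{THM}

Let us explain the idea. A vector bundle on a stack assigns to each one-parameter subgroup of each stabilizer the sum of the squares of its weights. This is a non-negative quadratic function on the cone over the Tits building of the stabilizer. It is conjugation invariant and constant in families. (For functions of this kind see \cite[Section 3]{KM}, where they represent characteristic classes, and \cite{HL}, where they serve as norms.) In Section \ref{sec-symplectic} we construct a smooth stack $\cY$ and a rational curve in it along which the stabilizer is $\SL(2)\times\SL(2)$, except at two points where it jumps to $\Sp(4)\times\SL(2)$. If stabilizers act faithfully on the bundle, one jump forces the quadratic function to be strictly larger on the first $\SL(2)$ than on the second, and the other jump forces the opposite.

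This obstruction is global, and $\cY$ is a union of two open quotient stacks. The main step is to make it local, by adding a point to which the whole curve specializes. The following theorem does this for any smooth stack with affine diagonal (see Theorem \ref{th-localization}).

\begin{THM} \label{th-intro-localization}
Let $\cY$ be a smooth stack with affine diagonal, $\sigma:\PP^1\to\cY$ a morphism and $c_1,\ldots,c_r\in\PP^1(\k)$. Then some open substack of $\cY$ containing the $\sigma(c_i)$ embeds as a dense open substack in a smooth stack $\cX$ with affine diagonal, in such a way that the rational map
$$\A^2\dashrightarrow \PP^1\xrightarrow{\ \sigma\ }\cY\dashrightarrow\cX$$
extends to a morphism $\A^2\to\cX$. The stabilizer at the image of the origin is a vector group.
\end{THM}

The proof extends a smooth groupoid across a divisor by rescaling it along its identity section. This operation is modeled on dilatations of group schemes \cite[Section 3.2]{BLR} and on the tangent groupoid \cite[Section II.5]{Connes}. The use of a high power of the equation of the divisor to absorb denominators is familiar from \cite{Elkik}.

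Over $\C$ the failure is already topological (see Theorem \ref{th-topological}). By contrast, proper Lie groupoids are locally linearizable \cite{Zung}.

\begin{THM} \label{th-intro-topological}
Let $\k=\C$. The stack $\cX$ has a presentation $[U/R]$ by smooth affine schemes, with a point $u\in U(\C)$ over $x$, such that for no classical open neighborhood $\Omega$ of $u$ does the Lie groupoid $R(\C)_{|\Omega}$ have a continuous representation on a complex vector bundle that is faithful on all isotropy groups.
\end{THM}

\begin{REM}
The stack $\cY$ is explicit. The construction of $\cX$ uses Artin approximation once, and we do not control the dimension of the stabilizer of $x$.
\end{REM}

\begin{QUESTION}
What is the least $d$ for which Theorem \ref{th-intro-main} holds with stabilizer $\G_a^d$ at $x$?
\end{QUESTION}

\noindent{\bf Notation.}
\begin{itemize}
\item Algebraic stacks are quasi-separated and of finite type over $\k$.
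\item For a scheme $Z$ and a morphism $w:Z\to\cW$, we write $\Aut(w)$ for the group space over $Z$ of automorphisms of $w$.
\item $BG$ is the classifying stack of a group $G$.
\item For a function $f$ on a scheme $U$, $U_f$ is the open set where $f$ is invertible.
\item For a groupoid $R\rightrightarrows U$, the source, target, inverse and composition are $s$, $t$, $i$ and $m$.
\end{itemize}

\section{Preliminaries}
\subsection{Quotient stacks and stabilizers}
Let $\cW=[V/\GL(n)]$ be a quotient stack. The standard representation of $\GL(n)$ defines a vector bundle $\cV$ on $\cW$, and for every $w:Z\to\cW$ the homomorphism $\Aut(w)\to\GL(w^*\cV)$ is a monomorphism. We call such a bundle \emph{faithful}. In particular $\Aut(w)$ is separated over $Z$. By \cite[Theorem 1.1]{Totaro} and its extension to non-normal stacks \cite{Gross}, a stack with affine stabilizers and the resolution property is a quotient stack.

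We will need to know that simply connected subgroups of stabilizers survive in the covers appearing in Theorem \ref{th-intro-main}.

\begin{lemma} \label{lem-lifting}
Let $\cW$ be a quotient stack and let $p:\cW\to\cX$ be either \'etale, or representable, separated and quasi-finite. Let $Z$ be a reduced scheme of finite type over $\k$, let $w:Z\to\cW$ be a morphism, and let $K$ be a simply connected semisimple group over $\k$. Then every homomorphism $K_Z\to\Aut(p\circ w)$ lifts uniquely to a homomorphism $K_Z\to\Aut(w)$.
\end{lemma}
\begin{proof}
Put $\tilde K=\Aut(w)\times_{\Aut(p\circ w)}K_Z$. The homomorphism $\tilde K\to K_Z$ is a base change of the diagonal of $p$. We must show that it has exactly one section that is a homomorphism.

Suppose $p$ is \'etale. Then $\tilde K\to K_Z$ is \'etale. It is also separated, because $\Aut(w)$ is separated over $Z$. Thus $\tilde K$ is a smooth group scheme over $Z$, and the identity components of its fibers form an open subgroup $\tilde K^\circ$ \cite[VI$_\mathrm{B}$, 3.10]{SGA3}. On each geometric fiber, $\tilde K^\circ\to K_Z$ is an \'etale homomorphism of connected algebraic groups. It is therefore a central isogeny, and so an isomorphism since $K$ is simply connected. Hence $\tilde K^\circ\to K_Z$ is an isomorphism. Its inverse is the required section. It is the only one, because every homomorphism $K_Z\to\tilde K$ lands in $\tilde K^\circ$.

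In the other case $\tilde K\to K_Z$ is a closed immersion. It is the stabilizer of the section $w$ for the action of $K_Z$ on $\cW\times_\cX Z$. The fibers of $\cW\times_\cX Z\to Z$ are finite and $K$ is connected, so $\tilde K$ contains all the $\k$-points of $K_Z$. As $K_Z$ is reduced, $\tilde K=K_Z$.
\end{proof}

\subsection{Smooth charts along a curve}
The next lemma produces a smooth chart through which a given curve factors. The proof follows the pattern of deformation, effectivity and approximation used in \cite{AHR}. It rests on two known results. Let $P$ be a finitely generated $\k$-algebra and $J\subset P$ an ideal, with completion $\hat P$ and henselization $P^h$ along $J$.
\begin{itemize}
\item[(E)] If $\cY$ is a noetherian stack with affine diagonal, then $\cY(\hat P)\to\varprojlim_n\cY(P/J^n)$ is an equivalence \cite[Corollary 1.5]{HR}.
\item[(A)] For any $n$, a solution in $\hat P$ of finitely many polynomial equations over $P$ is congruent modulo $J^n$ to a solution in $P^h$. This consequence of Popescu's theorem is \cite[Tag 0AH5]{Stacks}.
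\end{itemize}

\begin{lemma} \label{lem-chart}
Let $\cY$ be a smooth stack with affine diagonal, $\sigma:\PP^1\to\cY$ a morphism and $c_1,\ldots,c_r\in\PP^1(\k)$ with $r\geq 1$. Then there are
\begin{itemize}
\item an affine open set $C\subset\PP^1$ containing the $c_i$,
\item an irreducible affine scheme $V$, smooth over $C$, with a section $\zeta:C\to V$,
\item a smooth morphism $q:V\to\cY$ with $q\circ\zeta\cong\sigma_{|C}$,
\end{itemize}
such that $\Omega_{V/C}$ and $\Omega_{V/\cY}$ are free.
\end{lemma}
\begin{proof}
Start with any affine open $C=\Spec D$ containing the $c_i$. Let $L$ be the pullback to $C$ of the cotangent complex of $\cY$. Since $\cY$ is smooth, $L$ is perfect of amplitude $[0,1]$. So for each $D$-module $N$ we have
$$\Ext^1(L,N)=0,\qquad \Ext^0(L,N)=\Theta\otimes_DN,$$
where $\Theta=\Ext^0(L,D)$ is a finitely generated $D$-module. The second group classifies the extensions of $\sigma_{|C}$ to the trivial square-zero extension $\Spec(D\oplus N)$ (see \cite{Olsson}). For $c\in C(\k)$, the space $\Theta\otimes_D\k(c)$ is the tangent space of $\cY$ at $\sigma(c)$.

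Choose generators $\theta_1,\ldots,\theta_n$ of $\Theta$. Put $P=D[T_1,\ldots,T_n]$ and $J=(T_1,\ldots,T_n)$. The element $\sum_j\theta_j\otimes T_j$ defines an extension $\sigma_1\in\cY(P/J^2)$ of $\sigma_{|C}$. By construction $\sigma_1$ is surjective on tangent spaces at every point of $C$. As $\cY$ is smooth and $C$ is affine, $\sigma_1$ extends successively to all the $P/J^l$. By (E) it extends to $\hat P$.

The resulting object of $\cY(\hat P)$ is defined over a finitely generated $P$-subalgebra of $\hat P$. Applying (A) to a presentation of this subalgebra gives an object of $\cY(P^h)$ extending $\sigma_1$. That object is defined over some affine \'etale $V\to C\times\A^n$ which is an isomorphism over $C\times\{0\}$. Let $\zeta:C\to V$ be the induced section and $q:V\to\cY$ the morphism we have obtained. We keep only the connected component of $V$ containing $\zeta(C)$. The module $\Omega_{V/C}$ is free on the $dT_j$.

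Both $V$ and $\cY$ are smooth and $q$ is surjective on tangent spaces along $\zeta(C)$, so $q$ is smooth near $\zeta(C)$. A projective module of constant rank over a semilocal ring is free. Hence there is $g\in\cO(V)$, non-zero at every $\zeta(c_i)$, such that on $V_g$ the morphism $q$ is smooth and $\Omega_{V/\cY}$ is free. Finally replace $C$ by $C'=C_{\zeta^*g}$ and $V$ by $V_g\times_CC'$.
\end{proof}

\section{Extending groupoids across a divisor} \label{sec-extension}
In this section we prove Theorem \ref{th-intro-localization}. We first extend schemes with a section, and then groupoids.

\subsection{Dilatations}
Let $A$ be a finitely generated $\k$-algebra that is a domain, and let $0\neq f\in A$. Let $B$ be a smooth $A_f$-algebra with an $A_f$-algebra homomorphism $\epsilon:B\to A_f$. Put $I=\ker\epsilon$ and assume that $I/I^2$ is free of rank $d$.

Choose $\xi_1,\ldots,\xi_d\in I$ giving a basis of $I/I^2$. Choose also $\eta_1,\ldots,\eta_l\in I^2$ such that the $\xi_i$ and $\eta_j$ together generate the $A_f$-algebra $B$. To get the $\eta_j$, take any finite set of generators and subtract from each a suitable $A_f$-linear combination of $1,\xi_1,\ldots,\xi_d$.

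\begin{definition} \label{def-dilatation}
For an integer $N\geq 0$ put $\xi_i'=\xi_i/f^N$ and $\eta_j'=\eta_j/f^N$. The \emph{$N$-th dilatation} of $B$ is the subalgebra
$$B_N=A[\xi_1',\ldots,\xi_d',\eta_1',\ldots,\eta_l']\subset B.$$
\end{definition}

Clearly $B_N[1/f]=B$, $\epsilon(B_N)=A$, and $f$ is not a zero divisor in $B_N$. Each element of $I$ is a polynomial over $A_f$ in the $\xi_i,\eta_j$ without constant term. Hence each element of $I^2$ is a polynomial all of whose monomials have degree at least two. Clearing the denominators of the coefficients we find, for $\nu=1,2$:
\begin{equation} \label{equ-estimate}
\text{for each } b\in I^\nu \text{ there is an integer } c \text{ with } b\in f^{\nu N-c}B_N \text{ for all } N.
\end{equation}

\begin{lemma} \label{lem-dilatation}
For all large $N$, the algebra $B_N$ is smooth over $A$, and $B_N/fB_N$ is the polynomial ring over $A/fA$ on $\xi_1',\ldots,\xi_d'$.
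\end{lemma}
\begin{proof}
Write $\eta_j=Q_j(\xi,\eta)$, where $Q_j$ has coefficients in $f^{-c}A$ and only monomials of degree at least two. For $N>c$ this gives
\begin{equation} \label{equ-eta}
\eta_j'=f\,Q_j'(\xi',\eta'),
\end{equation}
where $Q_j'$ has coefficients in $A$ and only monomials of degree at least two. In particular $\eta_j'\in fB_N$, so the $\xi_i'$ generate $B_N/fB_N$ over $A/fA$.

Since $B$ is smooth over $A_f$, its $I$-adic completion is $A_f[[\xi]]=A_f[[\xi']]$. Consider the expansions of the $\eta_j'$ in this ring. They have no constant terms. By \eqref{equ-eta}, their homogeneous parts of degree $n$ are polynomials over $A$ in the $\xi'_i$ and in their parts of degree less than $n$. By induction all their coefficients lie in $A$. We thus get a homomorphism of $A$-algebras $B_N\to A[[\xi']]$, and hence a homomorphism $B_N/fB_N\to(A/fA)[[\xi']]$ sending each $\xi_i'$ to itself. So the $\xi_i'$ satisfy no polynomial relation in $B_N/fB_N$.

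Now $f$ is a non-zero divisor in $A$ and in $B_N$, and $B_N/fB_N$ is flat over $A/fA$. By the local criterion of flatness, $B_N$ is flat over $A$ at all primes containing $f$. It is flat at the other primes because $B_N[1/f]=B$. Its fibers are affine spaces over $\{f=0\}$ and are fibers of $B$ elsewhere. Hence $B_N$ is smooth over $A$.
\end{proof}

\subsection{Dilatations of groupoids}
\begin{theorem} \label{th-groupoid}
Let $U=\Spec A$ be an irreducible affine variety, $0\neq f\in A$ and $U_0=\Spec A/fA$. Let $R^\circ\rightrightarrows U_f$ be a smooth groupoid with $R^\circ$ affine, and suppose the conormal bundle of its identity section is free of rank $d$. Then there is a smooth groupoid $R\rightrightarrows U$ with $R$ affine, for which $U_f$ and $U_0$ are invariant, such that:
\begin{itemize}
\item[(1)] its restriction to $U_f$ is $R^\circ$;
\item[(2)] its restriction to $U_0$ is the group scheme $\G_a^d\times U_0$.
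\end{itemize}
\end{theorem}
\begin{proof}
Regard $B=\cO(R^\circ)$ as an $A_f$-algebra through $s$, and let $\epsilon$ be given by the identity section. We take $R=\Spec B_N$. By Lemma \ref{lem-dilatation}, for large $N$ the source extends to a smooth morphism $s:R\to U$, and the identity section extends too. We now extend the other structure maps. Only finitely many elements, none depending on $N$, will be estimated below, so a single large $N$ works throughout.

{\bf Step 1:} The target. For $a\in A$ we have $t^*a-a\in I$. Apply \eqref{equ-estimate} with $a$ running over a finite set of generators of the $\k$-algebra $A$. For large $N$ we get $t^*A\subset B_N$ and
\begin{equation} \label{equ-target}
t^*a\equiv a \pmod{f^2B_N}\qquad\text{for all } a\in A.
\end{equation}
So $t$ extends to $R\to U$. Taking $a=f$ gives $t^*f=f\mu$ with $\mu\in 1+fB_N$. The element $\mu$ is invertible both in $B_N[1/f]$ and in $B_N/fB_N$, so it is a unit of $B_N$.

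{\bf Step 2:} First order formulas. Let $R_2^\circ$ be the scheme of pairs $(r_1,r_2)$ of arrows of $R^\circ$ with $s(r_1)=t(r_2)$, and let $p_1,p_2$ be its projections. Regard $B^{(2)}=\cO(R_2^\circ)$ as an $A_f$-algebra through $s\circ p_2=s\circ m$. The ideal $J$ of the pairs of identity arrows is generated by $p_1^*I$ and $p_2^*I$, and $B^{(2)}/J=A_f$. We claim that for $b\in I$,
\begin{equation} \label{equ-first-order}
m^*b-p_1^*b-p_2^*b\in J^2,\qquad i^*b+b\in I^2.
\end{equation}
The first expression lies in $J$, so it is congruent modulo $J^2$ to $p_1^*b_1+p_2^*b_2$ for some $b_1,b_2\in I$. Its pullbacks along $r\mapsto(r,1)$ and $r\mapsto(1,r)$ are zero, which gives $b_1\in I^2$ and $b_2\in I^2$. This proves the first formula. The second is the pullback of the first along $r\mapsto(r,r^{-1})$.

{\bf Step 3:} The inverse. We have $i^*A=t^*A\subset B_N$. Let $v$ be one of the $\xi_i$ or $\eta_j$. By \eqref{equ-first-order} and \eqref{equ-estimate}, $i^*v+v\in f^NB_N$ for large $N$. Therefore
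$$i^*(v/f^N)=\mu^{-N}\,i^*v/f^N\in B_N,$$
and $i$ extends to an involution of $R$. In particular $t=s\circ i$ is smooth.

{\bf Step 4:} The composition. Let $B_N^{(2)}$ be the coordinate ring of $R\times_{s,U,t}R$. It is smooth over $A$ through $s\circ p_2$, and in it $p_1^*f=f\cdot p_2^*\mu$. Hence $B_N^{(2)}[1/f]=B^{(2)}$ and $B_N^{(2)}\subset B^{(2)}$.

The $A_f$-algebra $B^{(2)}$ is generated by the elements $p_1^*v$ and $p_2^*v$, with $v$ as in Step 3. These lie in $J$ and in $f^NB_N^{(2)}$. As in \eqref{equ-estimate}, it follows that each element of $J^2$ lies in $f^{2N-c}B_N^{(2)}$ for some $c$ independent of $N$. So for large $N$, \eqref{equ-first-order} gives
\begin{equation} \label{equ-composition}
m^*(v/f^N)\in (p_2^*\mu)^N\,p_1^*(v/f^N)+p_2^*(v/f^N)+fB_N^{(2)}.
\end{equation}
Since $m^*$ is $A$-linear, $m^*B_N\subset B_N^{(2)}$. Thus $m$ extends.

{\bf Step 5:} Conclusion. The groupoid axioms are equalities of morphisms to affine schemes, with sources that are smooth over $U$. They hold after inverting $f$, so they hold everywhere. By Step 1, $U_f$ and $U_0$ are invariant, and (1) is clear. Over $U_0$ we have $s=t$ by \eqref{equ-target}, and the scheme of arrows is $\A^d\times U_0$ with coordinates $\xi_i'$ by Lemma \ref{lem-dilatation}. As $\mu\equiv 1$ modulo $f$, formula \eqref{equ-composition} says that composition is addition in these coordinates. This proves (2).
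\end{proof}

\begin{example}
Let $A=\k[f]$ and let $R^\circ$ be the group scheme $\G_m\times U_f$ with coordinate $g$. We can take $\xi=g-1$ and $\eta=(g-1)^2/g$. Then $B_N=\k[f,\xi',(1+f^N\xi')^{-1}]$, which for $N\geq 1$ is the usual degeneration of $\G_m$ to $\G_a$.
\end{example}

\subsection{Specializing a rational curve to a point}
Let $\pi:\A^2\setminus\{0\}\to\PP^1$ be the projection. Here is the precise form of Theorem \ref{th-intro-localization}.

\begin{theorem} \label{th-localization}
Let $\cY$ be a smooth stack with affine diagonal, $\sigma:\PP^1\to\cY$ a morphism and $c_1,\ldots,c_r\in\PP^1(\k)$ with $r\geq 1$. Then there are a non-constant homogeneous polynomial $f$ on $\A^2$ vanishing at no $c_i$, a smooth groupoid $R\rightrightarrows U$ of smooth affine schemes with $U$ irreducible, and a morphism $e:\A^2\to U$, such that $\cX=[U/R]$ has the following properties.
\begin{itemize}
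\item[(1)] $\cX$ is smooth and irreducible, with affine diagonal.
\item[(2)] A dense open substack $\cX^\circ\subset\cX$ is identified with an open substack of $\cY$. The morphism $\A^2_f\to\cX$ induced by $e$ lands in $\cX^\circ$ and is isomorphic to $\sigma\circ\pi$.
\item[(3)] The image $x$ of $e(0)$ in $\cX$ is a closed point with stabilizer $\G_a^d$, for some $d$.
\end{itemize}
\end{theorem}
\begin{proof}
Take $C$, $V$, $\zeta$ and $q$ as in Lemma \ref{lem-chart}. Let $f$ be a product of linear forms whose zero set is the non-empty finite set $\PP^1\setminus C$. Then $\A_f^2\cong C\times\G_m$. Put
$$U^\circ=V\times_C\A^2_f\cong V\times\G_m.$$
This irreducible affine scheme is smooth over $\A^2_f$, and $\zeta$ gives a section with free conormal bundle. By Lemma \ref{lem-dilatation}, there is a smooth affine morphism $U\to\A^2$ with $U_f=U^\circ$ such that the section extends to $e:\A^2\to U$. The scheme $U$ is smooth over $\k$. It is irreducible because $U_f$ is dense in it.

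The composite $U_f\to V\to\cY$ is smooth, and $\Omega_{U_f/\cY}$ is free since $\Omega_{V/\cY}$ is. Let $\cX^\circ\subset\cY$ be its image and put $R^\circ=U_f\times_\cY U_f$, so that $\cX^\circ=[U_f/R^\circ]$. The scheme $R^\circ$ is affine because the diagonal of $\cY$ is. The conormal bundle of its identity section is $\Omega_{U_f/\cY}$. So Theorem \ref{th-groupoid} extends $R^\circ$ to a smooth groupoid $R\rightrightarrows U$ with $R$ affine.

Now (1) holds because $U$ is smooth and irreducible and $R\to U\times U$ is affine. Statement (2) follows from $q\circ\zeta\cong\sigma_{|C}$. The complement of $\cX^\circ$ is the closed substack $U_0\times B\G_a^d$. Since $f(0)=0$ we have $e(0)\in U_0$, and (3) follows.
\end{proof}

\section{A symplectic obstruction to faithful bundles} \label{sec-symplectic}
We now construct the stack and the curve to which Theorem \ref{th-localization} will be applied. Let $E=\k^2$ with its standard symplectic form, and let $F=E\oplus E$ be the orthogonal sum. Put
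$$H=\SL(E)\times\SL(E),\qquad G=\Sp(F)\times\SL(E).$$
Both groups are semisimple and simply connected. We consider two embeddings $j_1,j_2:H\to G$, given by
$$j_1(h_1,h_2)=(h_1\oplus h_2,\ h_1),\qquad j_2(h_1,h_2)=(h_1\oplus h_2,\ h_2).$$
Let $\lambda:\G_m\to\SL(E)$ be the one-parameter subgroup $a\mapsto\operatorname{diag}(a,a^{-1})$, and let $T\subset H$ be the diagonal maximal torus.

\begin{lemma} \label{lem-characters}
Let $\rho_1$ and $\rho_2$ be finite dimensional representations of $G$ such that $\rho_1\circ j_1$ and $\rho_2\circ j_2$ have isomorphic restrictions to $T$. Then the one-parameter subgroup $(1,\lambda)$ of $G$ acts trivially in both $\rho_1$ and $\rho_2$.
\end{lemma}
\begin{proof}
The cocharacter lattice of the diagonal torus of $G$ has the basis
$$\alpha_1=(\lambda\oplus 1,\ 1),\qquad\alpha_2=(1\oplus\lambda,\ 1),\qquad\beta=(1,\ \lambda).$$
For $n=1,2$ define a quadratic form on this lattice by $q_n(\alpha)=\sum_\chi\langle\chi,\alpha\rangle^2$, the sum being over the weights of $\rho_n$ with multiplicity. It is invariant under the Weyl group of $G$. This group contains an element exchanging $\alpha_1$ and $\alpha_2$, and an element that fixes both and changes the sign of $\beta$. So with $a_n=q_n(\alpha_1)$ and $b_n=q_n(\beta)$ we have
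$$q_n(\alpha_2)=a_n,\qquad q_n(\alpha_1+\beta)=q_n(\alpha_2+\beta)=a_n+b_n.$$
The cocharacter $(\lambda,1)$ of $T$ is sent by $j_1$ to $\alpha_1+\beta$ and by $j_2$ to $\alpha_1$. The cocharacter $(1,\lambda)$ of $T$ is sent by $j_1$ to $\alpha_2$ and by $j_2$ to $\alpha_2+\beta$. The hypothesis therefore gives
$$a_1+b_1=a_2,\qquad a_1=a_2+b_2.$$
Hence $b_1+b_2=0$. Each $b_n$ is the sum of the squares of the weights of $\beta$ in $\rho_n$, so all these weights vanish.
\end{proof}

\begin{proposition} \label{prop-Y}
There is an irreducible smooth stack $\cY$ with affine diagonal, containing a scheme as a dense open substack, and a morphism $\gamma:\PP^1\times BH\to\cY$, with the following property. The stabilizers of the images of $0$ and $\infty$ are isomorphic to $G$, in such a way that $\gamma$ induces $j_1:H\to G$ at $0$ and $j_2:H\to G$ at $\infty$.
\end{proposition}
\begin{proof}
Let $G$ act on $\Hom(E,F)$ by $(g,h)\cdot\phi=g\phi h^{-1}$, and put $\cM=[\Hom(E,F)/G]$. An object of $\cM$ over a scheme is a triple $(\cF,\cE,\phi)$, where $\cF$ and $\cE$ are symplectic vector bundles of ranks $4$ and $2$ and $\phi:\cE\to\cF$ is a linear map. The equation $\phi^*\omega_\cF=\delta\,\omega_\cE$ defines a morphism $\delta:\cM\to\A^1$.

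Let $\cM^\circ$ be the open substack where $\delta$ is invertible. There $\phi$ is an isomorphism onto a symplectic subbundle $\cP_1$, and $\cF=\cP_1\oplus\cP_2$ with $\cP_2=\cP_1^\perp$. This gives an isomorphism
$$\cM^\circ\xrightarrow{\ \cong\ }\G_m\times BH,\qquad(\cF,\cE,\phi)\mapsto(\delta,\cP_1,\cP_2).$$
Its inverse takes $\cF=\cP_1\oplus\cP_2$, takes $\cE$ to be $\cP_1$ with the form $\delta^{-1}\omega_{\cP_1}$, and takes $\phi$ to be the inclusion.

Let $\cY_0$ be obtained by gluing two copies $\cM_1$, $\cM_2$ of $\cM$ along $\cM^\circ$ by means of
\begin{equation} \label{equ-gluing}
(\delta,\cP_1,\cP_2)\mapsto(\delta^{-1},\cP_2,\cP_1).
\end{equation}
This stack is smooth and irreducible. It maps to $\PP^1$, and $\cM_1$, $\cM_2$ are the preimages of the two standard affine charts. So $\cY_0\to\PP^1$ has affine diagonal, and hence so does $\cY_0$. The gluing \eqref{equ-gluing} preserves $\cP_1\oplus\cP_2$, so the universal rank $4$ bundles glue to a vector bundle $\cF$ on $\cY_0$.

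Let $\cY$ be the total space of $\cF^{\oplus 4}$. It is again smooth and irreducible with affine diagonal. Over $\cM_1$ it is
$$[(\Hom(E,F)\times\Hom(\k^4,F))/G].$$
The group $G$ acts freely on the open set of pairs of injective maps. So $\cY$ has a dense open substack that is an algebraic space, and hence one that is a scheme.

Let $\tau$ be the coordinate on $\PP^1$, and let $(\cP_1,\cP_2)$ be the universal object on $BH$, with inclusions $\iota_n:\cP_n\to\cP_1\oplus\cP_2$. We map $\{\tau\neq\infty\}\times BH$ to $\cM_1$ and $\{\tau\neq0\}\times BH$ to $\cM_2$ by the triples
$$(\cP_1\oplus\cP_2,\ \cP_1,\ \tau\iota_1)\qquad\text{and}\qquad(\cP_1\oplus\cP_2,\ \cP_2,\ \tau^{-1}\iota_2)$$
respectively. On the overlap these correspond to $(\tau^2,\cP_1,\cP_2)$ and $(\tau^{-2},\cP_2,\cP_1)$, which are identified by \eqref{equ-gluing}. We thus get a morphism $\PP^1\times BH\to\cY_0$. Let $\gamma$ be its composite with the zero section $\cY_0\to\cY$. At $\tau=0$ and at $\tau=\infty$ the map $\phi$ vanishes, so the stabilizer is all of $G$. The two triples above show that the homomorphisms from $H$ are $j_1$ and $j_2$.
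\end{proof}

\begin{remark}
In characteristic zero the points $\gamma(0)$ and $\gamma(\infty)$ have linearly reductive stabilizers, and each has an open neighborhood that is the quotient of a vector space by $G$. Lemma \ref{lem-characters} gives an obstruction only when both points are present and are joined by the curve. Theorem \ref{th-localization} ensures that this happens in every \'etale neighborhood of $x$.
\end{remark}

\section{Proof of the main theorem} \label{sec-proof}
Take $\cY$ and $\gamma$ from Proposition \ref{prop-Y}. Let $\sigma:\PP^1\to\cY$ be the composite of $\PP^1\to\PP^1\times BH$ with $\gamma$. Apply Theorem \ref{th-localization} with $c_1=0$ and $c_2=\infty$, and let $\cX=[U/R]$, $f$, $e$ and $x$ be the result. We write $\bar e:\A^2\to\cX$ for the morphism induced by $e$.

Let $\ell_1,\ell_2\subset\A^2$ be the lines through the origin corresponding to $c_1,c_2$. Then $\ell_n\setminus\{0\}\subset\A^2_f$. By Theorem \ref{th-localization}(2), the morphism $\gamma$ provides a homomorphism of group schemes
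\begin{equation} \label{equ-family}
H\times\A^2_f\to\Aut(\bar e_{|\A^2_f}),
\end{equation}
whose fiber at any $\k$-point of $\ell_n\setminus\{0\}$ is $j_n:H\to G$.

\begin{proof}[Proof of Theorem \ref{th-intro-main}]
By Theorem \ref{th-localization}, $\cX$ is smooth and irreducible with affine diagonal, and $x$ is closed with stabilizer $\G_a^d$. It shares a dense open substack with $\cY$, so it has a dense open substack that is a scheme. Let $p:\cW\to\cX$ be as in (a), (b) or (c), and suppose $\cW$ is a quotient stack. Let $\cV$ be a faithful vector bundle on $\cW$.

{\bf Step 1:} We find an integral surface $Z$, a quasi-finite morphism $\psi:Z\to\A^2$ with $0$ in its image, and a morphism $w:Z\to\cW$ with $p\circ w\cong\bar e\circ\psi$.

Consider $\cW'=\cW\times_\cX\A^2$. It has a point over $0$. In case (a), $\cW'$ is a Deligne--Mumford stack \'etale over $\A^2$, and we take for $Z$ a connected affine \'etale chart around such a point. In case (b), $\cW'$ is a scheme, flat and quasi-finite over $\A^2$. All its irreducible components are surfaces, and we take one through a point over $0$, with its reduced structure. In case (c), $\cW'$ is finite and surjective over $\A^2$. We take a reduced irreducible component that dominates $\A^2$, and therefore surjects onto it.

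{\bf Step 2:} We find points over the two lines. Let $Z^\circ=\psi^{-1}(\A^2_f)$. It is a non-empty open subset of $Z$, so it is connected. The set $\psi^{-1}(\ell_n)$ is non-empty and is cut out by one equation, so it contains a curve by Krull's principal ideal theorem. As $\psi^{-1}(0)$ is finite, there is a point $z_n\in Z^\circ(\k)$ lying over $\ell_n\setminus\{0\}$, for $n=1,2$.

{\bf Step 3:} We compare the fibers of $\cV$ at these points. By Lemma \ref{lem-lifting}, the pullback of \eqref{equ-family} to $Z^\circ$ lifts to a homomorphism $H\times Z^\circ\to\Aut(w_{|Z^\circ})$. So $H$ acts on the vector bundle $w^*\cV$ over $Z^\circ$, preserving each fiber. The weight spaces of $T$ are direct summands of this bundle, and they have constant rank because $Z^\circ$ is connected. Hence the fibers at $z_1$ and $z_2$ are isomorphic representations of $T$.

Now apply Lemma \ref{lem-lifting} at the point $z_n$, with $K=G$. The identification $G\cong\Aut(p(w(z_n)))$ lifts to a homomorphism $G\to\Aut(w(z_n))$, which is necessarily injective. Since $\cV$ is faithful, the fiber of $w^*\cV$ at $z_n$ becomes a faithful representation $\rho_n$ of $G$. By the uniqueness in Lemma \ref{lem-lifting}, the action of $H$ on this fiber is $\rho_n\circ j_n$.

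Thus $\rho_1\circ j_1$ and $\rho_2\circ j_2$ have isomorphic restrictions to $T$. By Lemma \ref{lem-characters}, neither $\rho_1$ nor $\rho_2$ is faithful. This contradiction shows that $\cW$ is not a quotient stack.

Finally, the \'etale cover in the definition of global type is a quotient stack. So is an \'etale neighborhood with the resolution property, since its stabilizers are affine. The last sentence of the theorem therefore follows from case (a).
\end{proof}

The argument used the vector bundle only through the characters of its fibers. It therefore applies to topological bundles as well, and gives Theorem \ref{th-intro-topological} with $u=e(0)$.

\begin{theorem} \label{th-topological}
Let $\k=\C$ and let $\Omega\subset U(\C)$ be a classical open neighborhood of $e(0)$. Then in any continuous representation of the groupoid $R(\C)_{|\Omega}$ on a complex vector bundle $\cV$ of finite rank, some isotropy group contains a circle that acts trivially.
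\end{theorem}
\begin{proof}
Choose an open ball $\Delta\subset\C^2$ around $0$ with $e(\Delta)\subset\Omega$. The set $\Delta^\circ=\Delta\setminus\{f=0\}$ is connected, and it contains a point $z_n$ of each line $\ell_n$. Through \eqref{equ-family}, the maximal compact subgroup $T_c$ of $T$ acts continuously on the fibers of $e^*\cV$ over $\Delta^\circ$. So the fibers at $z_1$ and $z_2$ are isomorphic representations of $T_c$.

The fiber at $z_n$ is a continuous representation of $G(\C)$. Let $G_c\subset G(\C)$ be the standard maximal compact subgroup, which contains $j_1(T_c)$ and $j_2(T_c)$. The restriction of this fiber to $G_c$ extends to an algebraic representation $\rho_n$ of $G$. Since $T_c$ is Zariski dense in $T$, the representations $\rho_1$ and $\rho_2$ satisfy the hypothesis of Lemma \ref{lem-characters}. Hence the circle $\{(1,\lambda(a)) : |a|=1\}\subset G_c$ acts trivially on the fiber of $\cV$ at $e(z_1)$.
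\end{proof}

\begin{thebibliography}{EHKV01}

\bibitem[Alp10]{Alper} J. Alper, \emph{On the local quotient structure of Artin stacks}, J. Pure Appl. Algebra 214 (2010).

\bibitem[AHR20]{AHR} J. Alper, J. Hall and D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. (2) 191 (2020), arXiv:1504.06467.

\bibitem[BLR90]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[BHM21]{BHM} D. Bragg, J. Hall and S. Mathur, \emph{Unipotent morphisms}, arXiv:2110.15041.

\bibitem[Con94]{Connes} A. Connes, \emph{Noncommutative geometry}, Academic Press, 1994.

\bibitem[EHKV01]{EHKV} D. Edidin, B. Hassett, A. Kresch and A. Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. 123 (2001).

\bibitem[Elk73]{Elkik} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) 6 (1973).

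\bibitem[Gro17]{Gross} P. Gross, \emph{Tensor generators on schemes and stacks}, Algebr. Geom. 4 (2017).

\bibitem[HR19]{HR} J. Hall and D. Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory 13 (2019).

\bibitem[HL14]{HL} D. Halpern-Leistner, \emph{On the structure of instability in moduli theory}, arXiv:1411.0627.

\bibitem[KM22]{KM} K. Kaveh and C. Manon, \emph{Toric principal bundles, piecewise linear maps and Tits buildings}, Math. Z. 302 (2022).

\bibitem[Kre13]{Kresch} A. Kresch, \emph{Flattening stratification and the stack of partial stabilizations of prestable curves}, Bull. Lond. Math. Soc. 45 (2013).

\bibitem[Ols06]{Olsson} M. Olsson, \emph{Deformation theory of representable morphisms of algebraic stacks}, Math. Z. 253 (2006).

\bibitem[Ray70]{Raynaud} M. Raynaud, \emph{Faisceaux amples sur les sch\'emas en groupes et les espaces homog\`enes}, Lecture Notes in Math. 119, Springer, 1970.

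\bibitem[Ryd15]{Rydh} D. Rydh, \emph{Noetherian approximation of algebraic spaces and stacks}, J. Algebra 422 (2015), arXiv:0904.0227.

\bibitem[SGA3]{SGA3} M. Demazure and A. Grothendieck, \emph{Sch\'emas en groupes I}, Lecture Notes in Math. 151, Springer, 1970.

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks project}, \url{https://stacks.math.columbia.edu}.

\bibitem[Tot04]{Totaro} B. Totaro, \emph{The resolution property for schemes and stacks}, J. Reine Angew. Math. 577 (2004), arXiv:math/0207210.

\bibitem[Zun06]{Zung} N. T. Zung, \emph{Proper groupoids and momentum maps: linearization, affinity, and convexity}, Ann. Sci. \'Ecole Norm. Sup. (4) 39 (2006).

\end{thebibliography}

\end{document}
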